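\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{problem}[lemma]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cG}{\mathcal{G}}\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cR}{\mathcal{R}}\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Density of non-uniform hyperbolicity for smooth symplectic cocycles}
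\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that symplectic cocycles with no zero Lyapunov exponent are dense in the H\"older, finitely differentiable and $C^\infty$ topologies, over every ergodic system whose support has positive upper box dimension. For Schr\"odinger operators on a strip with a generic potential, we show that every interval contains a positive measure set of energies at which no exponent vanishes.
\end{abstract}


\maketitle

\section{Introduction}

When one asks how often a conservative linear cocycle is hyperbolic, the word may mean that \emph{some} Lyapunov exponent is non-zero, or that \emph{all} of them are. The second meaning is the one required by Pesin theory. Over a general base dynamics, the following is known.
\begin{enumerate}
\item For $\SL(2,\R)$ the two meanings agree. Avila \cite{Av} proved that hyperbolicity is dense in all the usual regularity classes, provided the base is not periodic.
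\item For $\Sp(2d,\R)$, Xu \cite{Xu} proved the corresponding theorem for the first meaning.
\end{enumerate}
For the second meaning and $d\geq 2$, results in high regularity have depended on special features of the base or of the cocycle. This paper is about that case.

Let $f$ be a homeomorphism of a compact metric space $X$, and let $\mu$ be an ergodic invariant probability measure. A continuous map $A:X\to\Sp(2d,\R)$ defines a cocycle with iterates $A_n(x)=A(f^{n-1}x)\cdots A(x)$. Its Lyapunov exponents are
\[
\lambda_1\geq\dots\geq\lambda_d\geq 0\geq-\lambda_d\geq\dots\geq-\lambda_1 .
\]
We call $A$ \emph{non-uniformly hyperbolic} if $\lambda_d>0$ (uniform hyperbolicity is not excluded). The pair $(f,\mu)$ is fixed throughout.

\begin{problem}\label{prob}
Is every smooth symplectic cocycle a limit, in the smooth topology, of non-uniformly hyperbolic ones?
\end{problem}

Xu asks the stronger question of simplicity of the spectrum, and points to the obstacle: little dynamical information is available when only some of the exponents vanish or coincide. Wang, Xu and Zhou \cite{WXZ} list the density of non-uniform hyperbolicity among the problems which remain unsolved for non-hyperbolic bases in high regularity. Density is the natural thing to ask for. Indeed, by Bochi--Viana \cite{BoV}, a $C^0$-generic symplectic cocycle with $\lambda_d>0$ is uniformly hyperbolic.

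We answer Problem \ref{prob} under the single assumption
\begin{equation}\tag{D}
\supp\mu\ \text{ has positive upper box dimension.}
\end{equation}
It holds whenever $\supp\mu$ contains a non-trivial connected set, and whenever $\mu$ is absolutely continuous on a manifold of positive dimension. Thus it covers all ergodic translations of tori, all skew-shifts, and all ergodic volume-preserving maps.

\begin{thm}\label{general}
Let $X$ be a compact smooth manifold, assume \textup{(D)}, and let $0\leq\alpha\leq\infty$. Then non-uniformly hyperbolic cocycles are dense in $C^\alpha(X,\Sp(2d,\R))$. The same holds for H\"older cocycles when $X$ is any compact metric space.
\end{thm}

What we use about these regularity classes is that bump functions have polynomial size. Let $V\subset C(X,\R)$ be a vector space containing the constants, with a topological vector space structure finer than the uniform one. We call $V$ \emph{tame} if for every neighborhood $\cN$ of $0$ there is $\kappa\geq1$ such that, for all $a\in X$ and $0<r<1/\kappa$, some $\chi\in V$ satisfies
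\[
0\leq\chi\leq1,\qquad \chi=1\text{ on }B(a,r/2),\qquad \chi=0\text{ off }B(a,r),\qquad r^\kappa\chi\in\cN .
\]
The H\"older spaces and the spaces $C^\alpha$ are tame.

\subsection{Schr\"odinger cocycles on the strip}

Fix a continuous function $W$ from $X$ to the real symmetric $d\times d$ matrices. For $v\in V^d$, consider the operators on $\ell^2(\Z,\C^d)$ given by
\[
(Hu)_n=u_{n+1}+u_{n-1}+(W+\diag v)(f^nx)\,u_n .
\]
If $W$ is the adjacency matrix of a finite graph, this is the Schr\"odinger operator with a scalar potential on the product of $\Z$ with that graph. Let $\lambda_d(E,v)$ be the smallest non-negative exponent of the transfer matrices
\[
\begin{pmatrix}E-W(x)-\diag v(x)&-\Id\\ \Id&0\end{pmatrix}.
\]

\begin{thm}\label{sch}
Assume \textup{(D)} and let $V$ be tame. For each $E\in\R$, the set of $v\in V^d$ with $\lambda_d(E,v)>0$ is dense.
\end{thm}

\begin{thm}\label{generic}
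Assume moreover that $V^d$ is a Baire space. For generic $v\in V^d$, the set $\{E:\lambda_d(E,v)>0\}$ meets every open interval in positive measure.
\end{thm}

On a strip it is $\lambda_d$, and not $\lambda_1$, which decides the spectral type. By Kotani--Simon \cite{KS}, the set $\{\lambda_d=0\}$ is an essential support of the absolutely continuous spectrum. Theorem \ref{generic} says that generically this support has full measure in no interval.

\subsection{Further comments}

Non-vanishing of all exponents is well understood for random products \cite{GM}, and there are general criteria for fiber-bunched cocycles over hyperbolic systems \cite{BV}. It is also known for classes of quasiperiodic cocycles at large coupling \cite{DK}. The closest density result is in \cite{WXZ}. It treats analytic cocycles over a circle rotation whose accelerations vanish. There the center bundle is dominated, so Xu's theorem can be applied to it. Over a general base the center bundle is only measurable, and need not persist under perturbation.

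Our theorems follow from a statement about one-parameter families. Let $J=\left(\begin{smallmatrix}0&\Id\\-\Id&0\end{smallmatrix}\right)$. For $z\in\C$, and continuous $A$ and $W$ as above, consider
\[
\text{(R)}\quad T(z,x)=e^{zJ}A(x),\qquad\qquad
\text{(S)}\quad T(z,x)=\begin{pmatrix}z-W(x)&-\Id\\ \Id&0\end{pmatrix}.
\]
For $b\in C(X,\R^d)$, set
\[
T^b(z,x)=T(z,x)\,\sigma_b(x),\qquad \sigma_b=\begin{pmatrix}\Id&0\\ \diag b&\Id\end{pmatrix}.
\]
The family $T^b$ has the same type as $T$. In case (S), it corresponds to $W+\diag b$.

\begin{thm}\label{main}
Assume \textup{(D)} and let $V$ be tame. Let $T$ be of type \textup{(R)} or \textup{(S)}, let $I$ be a bounded open interval, and let $\cN$ be a neighborhood of $0$ in $V$. Then there is $b\in\cN^d$ such that $T^b(t,\cdot)$ is non-uniformly hyperbolic for a positive measure set of $t\in I$.
\end{thm}

One step of the proof resembles Avila's local regularization \cite{Av}, which we use in Section \ref{sec4}. He places a real parameter interval as the diameter of a half-disc on which the cocycle is uniformly hyperbolic. The Poisson formula then expresses an average of the Lyapunov exponent over the diameter through uniformly hyperbolic data, which depend well on the cocycle. In higher dimension this applies to $\lambda_1+\dots+\lambda_d$, which is harmonic in the half-disc. It does not apply to $\lambda_d$, which is not.

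We work with another object, built from the Green matrix. If some exponents vanish throughout an interval, then the real part of the Green matrix on that interval sees only the hyperbolic directions. Near a typical parameter, these directions have a Taylor expansion to any order, even without domination. After subtracting their contribution, we obtain a bounded holomorphic function on a small half-disc whose real part almost vanishes on the diameter. The Poisson formula then shows that the Green matrix at \emph{real} parameters changes by $O(N^{-\infty})$, off a very small set, under perturbations made at least $N$ steps away (Theorem \ref{reg}). On the other hand, (D) provides bumps of polynomial size which an orbit meets for the first time after about $N$ steps. Jensen's inequality shows that the two facts are incompatible.

Theorem \ref{reg} is related in spirit to Remling's oracle theorem \cite{Re}; see \cite{CF} for matrix-valued operators. The input from Kotani theory is Lemma \ref{kotani}, whose first step follows \cite{KS}. Its conclusion appears in \cite{KS} and \cite{Xu} when all exponents vanish, and a version for partially hyperbolic cocycles with two-dimensional center is due to Ge--Jitomirskaya--You \cite{GJY}. We include a proof of the form we need. Fractional moments of Green functions are used as in \cite{AM}.

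Two cases of the density question are not settled here. We do not treat the analytic and Gevrey classes, which are not tame. Nor do we treat supports of box dimension zero, except in the $C^0$ topology (Remark \ref{C0}). For the top exponent, both cases are covered by \cite{Av} and \cite{Xu}. We make no claim about simplicity of the spectrum.

\subsection{Outline of the paper}

Section \ref{sec2} proves the regularization estimate, Theorem \ref{reg}, for both types of families at once. Section \ref{sec3} deduces Theorem \ref{main}, and from it Theorems \ref{general} and \ref{sch}. Section \ref{sec4} contains the proof of Theorem \ref{generic}.

\section{Regularizing the dependence on distant perturbations}\label{sec2}

Fix $T$ and $I$, and write $T_n(z,x)$, $n\in\Z$, for the iterates. We only consider $b$ whose components are bounded by $1$. Objects attached to $T^b$ carry a subscript $b$. Constants $C,c>0$ do not depend on $x$, on $b$, or on $z$ in a given bounded set. Conjugates and real and imaginary parts of matrices are taken entrywise, and $B^\top$ is the transpose of $B$.

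For $z$ in the upper half plane $\HH$, the cocycle $T(z,\cdot)$ is uniformly hyperbolic (Lemma \ref{uh}). Let $U(z,x)$ and $S(z,x)$ be its unstable and stable spaces, and let $P^u,P^s$ be the associated projections. The \emph{Green matrix} is
\[
G(z,x)=-J\,(P^u-P^s).
\]
For each $x$, these objects have boundary values at almost every real $t$, denoted by the same letters. For $1\leq k\leq d$, we say that $T$ is \emph{$k$-reflectionless at $x$} if
\[
\dim\big(\overline{U(t,x)}\cap S(t,x)\big)\geq k\qquad\text{for almost every }t\in I .
\]
This property depends only on the orbit of $x$.

\begin{thm}\label{reg}
Let $Y\subset I$ be a compact set of positive measure such that $T(t,\cdot)$ has exactly $2k$ zero exponents for all $t\in Y$. For every $Q\geq1$ there are $N_0$ and a compact set $\cG\subset Y\times X$, with $(\mathrm{Leb}\times\mu)(\cG)\geq|Y|/2$, having the following property.

Let $(t_0,\xi)\in\cG$ and $N\geq N_0$. Suppose that $b(f^m\xi)=0$ for $|m|\leq N$, and that $T$ and $T^b$ are both $k$-reflectionless at $\xi$. Then
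\[
\big|\{t:\ |t-t_0|\leq\tfrac12N^{-1/2},\ \|G(t,\xi)-G_b(t,\xi)\|>N^{-Q}\}\big|\leq N^{-Q}.
\]
\end{thm}

\subsection{Complex parameters and uniform hyperbolicity}

The facts in this subsection are standard in nature. We prove them because we need uniform constants. For Hardy spaces and outer functions we refer to \cite{Ga}.

For $w=(p,q)\in\C^{2d}$, put $w_\pm=(p\pm iq)/\sqrt2$. Define the symplectic form $\omega$ and the Hermitian form $h$ by
\[
\omega(w,w')=w^\top Jw'=i(w_+^\top w'_--w_-^\top w'_+),\qquad h(w,w')=i\,\omega(\overline w,w').
\]
Then $h(w):=h(w,w)=|w_+|^2-|w_-|^2=-2\im p^*q$. Real symplectic matrices preserve $h$. For $y=\im z>0$ we have
\begin{equation}\label{mono}
h(Tw)\geq h(w),\qquad h(T_2w)\geq h(w)+cy|w|^2 .
\end{equation}
In case (R), this holds because $e^{zJ}$ multiplies $w_\pm$ by $e^{\mp iz}$. In case (S), it follows from $h(Tw)=h(w)+2y|p|^2$.

\begin{lemma}\label{uh}
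For $z\in\HH$ there are invariant Lagrangian subspaces
\[
U=\{w_-=Z^uw_+\},\qquad S=\{w_+=Z^sw_-\}.
\]
The symmetric matrices $Z^u$ and $Z^s$ are holomorphic in $z$, continuous in $(x,b)$, and have norm at most $1-cy$. For $n\geq0$,
\[
\|T_{-n}|U\|+\|T_n|S\|\leq Cy^{-1/2}e^{-cyn}.
\]
If $b(f^mx)=0$ for $|m|\leq N$, then $\|G(z,x)-G_b(z,x)\|\leq Cy^{-3}e^{-cyN}$.
\end{lemma}

\begin{proof}
Let $(w_m)_{-n\leq m\leq0}$ be an orbit with $h(w_{-n})\geq0$. By \eqref{mono}, $h(w_m)$ is non-decreasing and
\[
h(w_{m+2})\geq h(w_m)+cy|w_m|^2\geq(1+cy)h(w_m).
\]
Since $h(w_0)\leq|w_0|^2$, this gives $|w_{-n}|\leq Cy^{-1/2}e^{-cyn}|w_0|$.

The Lagrangians on which $h\geq0$ are the graphs $\{w_-=Zw_+\}$ with $Z$ symmetric and $\|Z\|\leq1$. This class is preserved by $T$. Take two such graphs $Z,Z'$ at $f^{-n}x$, with images $Z_n,Z'_n$ at $x$. Let $\tau,\tau'$ be the corresponding maps $(w_0)_+\mapsto(w_{-n})_+$. Conservation of $\omega$ gives
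\begin{equation}\label{wronsk}
Z'_n-Z_n=\tau^\top(Z'-Z)\,\tau'.
\end{equation}
Hence $\|Z'_n-Z_n\|\leq Cy^{-1}e^{-cyn}$. So $Z_n$ converges, locally uniformly in $z$ and uniformly in $(x,b)$, to a limit $Z^u$ which does not depend on the initial graphs. The same estimate bounds $\|Z^u-Z^u_b\|$ by $Cy^{-1}e^{-cyN}$. On $U$ we have $h(w_0)\geq cy|w_{-2}|^2\geq c'y|w_0|^2$, which bounds $\|Z^u\|$.

Reversing time and the sign of $h$ gives the statements about $S$. The last assertion follows from
\[
(P^uw)_+=(\Id-Z^sZ^u)^{-1}(w_+-Z^sw_-).\qedhere
\]
\end{proof}

The functions $Z^u$ and $Z^s$ are bounded on $\HH$, and $\det(\Id-Z^sZ^u)$ does not vanish there. So for almost every real $t$, their boundary values define transverse invariant Lagrangians along the orbit of $x$. We have $h\geq0$ on $U(t,x)$ and $h\leq0$ on $S(t,x)$. Moreover $\overline U=\{w_+=\overline{Z^u}w_-\}$, so that
\begin{equation}\label{meet}
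\overline U\cap S\neq0\iff\det(Z^s-\overline{Z^u})=0 .
\end{equation}

Let $\tau_n(z,x)$ be the matrix of $T_{-n}(z,x)|U$ in the coordinate $w_+$. Let $\rho$ be the harmonic measure of $\HH$ at $i$.

\begin{lemma}\label{frac}
The matrix $G$ is symmetric and $\im G\geq0$. The entries of $G$ and $\tau_n$ belong to the Smirnov class, and for all $x$, $b$ and $n\geq0$,
\begin{gather}
\int\|G(t,x)\|^{1/2}d\rho+\int\|\tau_n(t,x)\|^{1/2}d\rho\leq C,\label{half}\\
\int_I\|T_{-n}P^u(t,x)\|^{1/4}dt+\int_I\|T_nP^s(t,x)\|^{1/4}dt\leq C.\label{quarter}
\end{gather}
\end{lemma}

\begin{proof}
The first statement follows from the identities
\begin{gather*}
w^\top Gw'=\omega(P^uw,P^sw')+\omega(P^uw',P^sw),\\
\im w^*Gw=h(P^uw)-h(P^sw).
\end{gather*}
A holomorphic function $F$ on $\HH$ with $\re F\geq0$ is in the Smirnov class, and satisfies Kolmogorov's inequality $\int|F|^{1/2}d\rho\leq\sqrt2\,|F(i)|^{1/2}$. By polarization, a similar bound holds for matrix functions with $\re w^*Fw\geq0$ for all $w$. This applies to $-iG$.

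Let $(a_1,a_2)$ be the first block row of $T_n(z,f^{-n}x)$ in the coordinates $(w_+,w_-)$. Apply $h(T_nw)\geq h(w)$, first with $w_-=0$ and then with $w_+=-a_1^{-1}a_2w_-$. This gives $\|a_1^{-1}\|\leq1$ and $\|a_1^{-1}a_2\|\leq1$. Now
\[
\tau_n=Fa_1^{-1},\qquad F=\big(\Id+a_1^{-1}a_2Z^u(z,f^{-n}x)\big)^{-1}.
\]
Here $\re w^*Fw\geq0$, and $\|F(i)\|\leq C$ by Lemma \ref{uh}. This proves \eqref{half}.

Finally, $\|T_{-n}P^u\|\leq C\|\tau_n\|(1+\|G\|)$, so the first half of \eqref{quarter} follows from the Cauchy--Schwarz inequality. The second half is symmetric.
\end{proof}

\subsection{When some exponents vanish on an interval}

\begin{lemma}\label{kotani}
Suppose that $T(t,\cdot)$ has at least $2k$ zero exponents for almost every $t\in I$. Then $T$ is $k$-reflectionless at $\mu$-almost every $x$.
\end{lemma}

\begin{proof}
\emph{Step 1: $h|U(t,x)$ has rank at least $k$ for almost every $(t,x)$.}
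Let $L^j(z)$ be the sum of the $j$ largest exponents of $T(z,\cdot)$, for $0\leq j\leq d$. It is the decreasing limit of the continuous, non-negative, subharmonic functions $2^{-n}\int\ln\|\wedge^jT_{2^n}\|\,d\mu$ (compare \cite{CS}).

Take $\phi\in C_c^\infty(I)$ with $\phi\geq0$. If $u$ is continuous and subharmonic, then in the sense of distributions
\[
\partial_y^2\int\phi(t)u(t+iy)\,dt\geq-\int\phi''(t)u(t+iy)\,dt .
\]
Passing to the limit, $\int\phi(t)L^j(t+iy)\,dt+Cy^2$ is convex for $|y|<1$. Therefore
\begin{equation}\label{lip}
y\mapsto\int\phi(t)L^j(t+iy)\,dt\quad\text{is Lipschitz near }y=0 .
\end{equation}
The function $g=L^d-L^{d-k}$ vanishes almost everywhere on $I$. Hence $\int\phi(t)g(t+iy)\,dt\leq Cy$ for small $y>0$.

For $z\in\HH$, the form $h$ is positive definite on $U$, and the exponents on $U$ are $\lambda_1,\dots,\lambda_d$. Let $e(z,x)$ be the $k$-th largest eigenvalue of $h|U(z,x)$ relative to the Euclidean norm. On a subspace of codimension $k-1$ in $U(z,x)$ we have $h(w)\leq e|w|^2$. By \eqref{mono}, $h(T_2w)\geq(1+cy/e)h(w)$ on that subspace.

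So, in the norms defined by $h$, the map $T_{-2}:U(z,f^2x)\to U(z,x)$ is a contraction whose $k$-th singular value is at most $(1+cy/e)^{-1/2}$. The same number bounds the norm of its $k$-th exterior power, which has top exponent $-2g(z)$. By subadditivity,
\[
4g(z)\geq\int\ln\big(1+cy/e(z,x)\big)\,d\mu(x).
\]
Divide by $y$ and integrate against $\phi$. Fatou's lemma gives
\[
\iint\phi(t)\,e(t,x)^{-1}d\mu\,dt<\infty .
\]
Thus $e(t,x)>0$ almost everywhere.

\emph{Step 2: a measurable invariant field of bilinear forms on $U(t,x)$, $t\in I$, vanishes almost everywhere.}
Let $B(t,x)$ be its matrix in the coordinate $w_+$. Invariance means that
\[
B(t,f^nx)=\tau_n^\top B(t,x)\tau_n,\qquad \tau_n=\tau_n(t,f^nx).
\]
Apply Poincar\'e recurrence to the map $x\mapsto B(\cdot,x)$, with values in the separable space of measurable functions on $I$. For almost every $x$, we get a sequence $n_j\to\infty$ such that $B(\cdot,f^{n_j}x)\to B(\cdot,x)$ in measure. Fix such an $x$, write $B=B(\cdot,x)$, and let $I'\subset I$ be a measurable set on which $B$ is bounded.

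For $M>1$, let $O_n$ be the outer function on $\HH$ with boundary modulus $\min\{1,M/\|\tau_n\|\}$ and with $O_n(i)>0$. By Lemma \ref{frac}, $O_n\tau_n$ is bounded by $M$ on $\HH$. By Lemma \ref{uh}, it tends to $0$ locally uniformly. So products of two of its entries tend to $0$ in the weak$^*$ topology of $L^\infty(\R)$. Consequently
\[
\int_{I'}O_n^2\operatorname{tr}\big(B(t,f^nx)B^*\big)\,d\rho\to0 .
\]
The functions $O_n^2B(\cdot,f^nx)=(O_n\tau_n)^\top B(O_n\tau_n)$ are uniformly bounded on $I'$. By bounded convergence, we may therefore replace $B(t,f^nx)$ by $B$ along the sequence $n_j$:
\[
\int_{I'}O_{n_j}^2\operatorname{tr}(BB^*)\,d\rho\to0 .
\]
On the other hand, by \eqref{half},
\[
\int|1-O_n^2|^2d\rho\leq2-2O_n(i)^2\leq4\int\ln^+(\|\tau_n\|/M)\,d\rho\leq CM^{-1/2}.
\]
Thus $\int_{I'}\operatorname{tr}(BB^*)\,d\rho=O(M^{-1/4})$. Letting $M\to\infty$, we get $B=0$ almost everywhere on $I'$, and hence on $I$.

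\emph{Step 3.} Since $T(t,x)$ is real, the bilinear form $(w,w')\mapsto h(P^u\overline w,w')$ on $U(t,x)$ is invariant. By Step 2 it vanishes. So the antilinear map $w\mapsto P^u\overline w$ sends $U$ into the radical of $h|U$. By Step 1, that radical has dimension at most $d-k$. The kernel of the map is $U\cap\overline S$, which therefore has dimension at least $k$. Its conjugate is $\overline U\cap S$.
\end{proof}

Put $K=P^u-P^s=JG$. The matrix $K+\overline K$ vanishes on $\overline U\cap S$ and on $U\cap\overline S$, and these two spaces are independent. Hence, if $T$ is $k$-reflectionless at $x$, then
\begin{equation}\label{rank}
\rank\re G(t,x)\leq2(d-k)\qquad\text{for almost every }t\in I .
\end{equation}

\subsection{Proof of Theorem \ref{reg}}

We need two lemmas. The first expands the hyperbolic directions to finite order, by the Lyapunov--Perron method.

Let $R,\Lambda\geq1$ be integers. We call $(t_0,\xi)\in Y\times X$ \emph{$(R,\Lambda)$-good} if there are polynomials $w^l_m(z)$ in $z-t_0$, of degree less than $R$ and with coefficients in $\R^{2d}$, as follows. They are indexed by $m\leq0$ when $1\leq l\leq d-k$, and by $m\geq0$ when $d-k<l\leq2(d-k)$, and they satisfy:
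\begin{enumerate}
\item the coefficients of $w^l_m$ have norm at most $\Lambda e^{-|m|/\Lambda}$;
\item $w^l_{m+1}(z)-T(z,f^m\xi)w^l_m(z)=O((z-t_0)^R)$ whenever both terms are defined;
\item the matrix $\cE(z)$ with columns $w^l_0(z)$ satisfies $|\det\cE(t_0)^\top J\cE(t_0)|\geq1/\Lambda$.
\end{enumerate}
If $k=d$, every point is good. The set of $(R,\Lambda)$-good points increases with $\Lambda$, and it is compact by a diagonal argument.

\begin{lemma}\label{jets}
For each $R$, almost every $(t_0,\xi)\in Y\times X$ is $(R,\Lambda)$-good for some $\Lambda$.
\end{lemma}

\begin{proof}
Assume $k<d$. Fix $t_0\in Y$, and let $\lambda=\lambda_{d-k}>0$ be the smallest positive exponent of $T(t_0,\cdot)$. Let $E^u\oplus E^c\oplus E^s$ be the Oseledets splitting according to the sign of the exponents. Write $\Pi_m$ for the projection onto $E^u$ at $f^m\xi$, and put $\Phi_{m,j}=T_{m-j}(t_0,f^j\xi)$. For almost every $\xi$ and every $\delta>0$, the usual tempered estimates \cite{BP} give
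\begin{align*}
\|\Phi_{m,j}(\Id-\Pi_j)\|&\leq C_\delta e^{\delta|j|}&&(j\leq m\leq0),\\
\|\Phi_{m,j}\Pi_j\|&\leq C_\delta e^{\delta|m|-\lambda(j-m)}&&(m\leq j\leq0).
\end{align*}
Let $\cX$ be the space of real sequences $(a_m)$, $m\to-\infty$, with $\limsup|m|^{-1}\ln|a_m|\leq-\lambda$. For $a\in\cX$, these estimates show that
\[
w_m=\sum_{j<m}\Phi_{m,j+1}(\Id-\Pi_{j+1})a_j-\sum_{m\leq j<0}\Phi_{m,j+1}\Pi_{j+1}a_j\qquad(m\leq0)
\]
belongs to $\cX$. It solves $w_{m+1}-T(t_0,f^m\xi)w_m=a_m$.

For the constant coefficients of $w^l_m$, $l\leq d-k$, take the backward orbits of a basis of $E^u(\xi)$. They belong to $\cX$. Condition (2) for each further coefficient is an equation of the kind just solved. Its right side is built from the earlier coefficients and from the bounded Taylor coefficients of $T$, so it lies in $\cX$. This constructs $w^l_m$ for $l\leq d-k$. The remaining polynomials are obtained from $E^s$ by reversing time.

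Since $\omega$ is preserved, $E^c$ is $\omega$-orthogonal to $E^u\oplus E^s$. So $\omega$ is non-degenerate on $E^u\oplus E^s$, which gives (3).
\end{proof}

The second lemma resembles the half-disc argument of \cite{Av}, but tolerates an error on the diameter.

\begin{lemma}\label{disc}
There are absolute constants $\theta\in(0,1)$ and $C$ with the following property. Let $g$ be holomorphic on $\D\cap\HH$ with $|g|\leq2$, and let $0<\delta\leq1$. Suppose that $\|\re g\|_{L^2(-1,1)}\leq\delta$, and that $|g(z)|\leq\delta$ for $|z-i/2|\leq1/8$. Then $\|g\|_{L^2(-1/2,1/2)}\leq C\delta^\theta$.
\end{lemma}

\begin{proof}
The contribution of the diameter is
\[
g_0(z)=\frac1{\pi i}\int_{-1}^1\frac{\re g(t)}{t-z}\,dt .
\]
We have $\|g_0\|_{L^2(\R)}\leq2\delta$ and $|\re g_0|\leq2$. Let $g_1=g-g_0$. Its real part is a bounded harmonic function on the half-disc which vanishes almost everywhere on the diameter. By the Poisson formula it is the integral of its values on the arc. So $g_1$ extends by reflection to a holomorphic function on $\D$, with $|\re g_1|\leq4$.

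For $|z-i/2|\leq1/8$ we have $|g_1|\leq C\delta$. The Borel--Carath\'eodory inequality gives $|g_1|\leq C$ for $|z|\leq3/4$. The two constants theorem then gives $|g_1|\leq C\delta^\theta$ for $|z|\leq1/2$.
\end{proof}

We now prove the theorem. Choose $R$ so large that
\begin{equation}\label{R}
\theta(R/4-1)/2\geq11Q+11 .
\end{equation}
Let $\cG$ be the set of $(R,\Lambda)$-good points, with $\Lambda$ so large that $\cG$ has measure at least $|Y|/2$. In the rest of this proof, constants may depend on $R$ and $\Lambda$. Let $t_0,\xi,N,b$ be as in the statement, with $N$ large, and put
\[
\epsilon=N^{-1/2},\qquad I_\epsilon=(t_0-\epsilon,t_0+\epsilon)\subset I .
\]
The first two steps below apply equally to $T$ and to $T^b$, with the same polynomials $w^l_m$. Indeed, the two cocycles agree at $f^m\xi$ for $|m|\leq N$.

\emph{The real part of $G$ is almost analytic.}
For $t\in I_\epsilon$, the errors $a_m=w^l_{m+1}(t)-T(t,f^m\xi)w^l_m(t)$ satisfy $|a_m|\leq C\epsilon^Re^{-|m|/\Lambda}$. For $l\leq d-k$, invariance of $P^s$ gives
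\[
P^s(t,\xi)\,w^l_0=(T_NP^s)(t,f^{-N}\xi)\,w^l_{-N}+\sum_{m=-N}^{-1}(T_{-m-1}P^s)(t,f^{m+1}\xi)\,a_m .
\]
By \eqref{quarter} and the subadditivity of $u\mapsto u^{1/4}$,
\[
\int_{I_\epsilon}|P^sw^l_0|^{1/4}dt\leq C(e^{-N/4\Lambda}+\epsilon^{R/4})\leq C\epsilon^{R/4}.
\]
For $l>d-k$, the same bound holds for $P^uw^l_0$. With $\Delta=\diag(\Id_{d-k},-\Id_{d-k})$, we thus have
\begin{equation}\label{err}
K\cE=\cE\Delta+\cR,\qquad\int_{I_\epsilon}\|\cR\|^{1/4}dt\leq C\epsilon^{R/4}.
\end{equation}

Define
\[
F=-J\cE\Delta,\qquad\Gamma=F(\cE^\top F)^{-1}F^\top,
\]
with $\Gamma=0$ if $k=d$. By (1) and (3), there is a disc of uniform radius around $t_0$ on which $(\cE^\top F)^{-1}$ and $\Gamma$ are holomorphic and uniformly bounded, say $\|\Gamma\|\leq C_0$. The function $\Gamma$ is real on the real axis, and it does not depend on $b$.

Since $\cE(t)$ is real, \eqref{err} gives $(\re G)\cE=F+O(\|\cR\|)$. If a symmetric matrix $B$ has rank at most $2(d-k)$ and $\cE^\top B\cE$ is invertible, then $B$ and $B\cE$ have the same range, and so
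\[
B=B\cE\,(\cE^\top B\cE)^{-1}(B\cE)^\top .
\]
By \eqref{rank}, this applies to $B=\re G(t,\xi)$ whenever $\|\cR(t)\|$ is small. Hence
\begin{equation}\label{local}
\min\{1,\|\re G(t,\xi)-\Gamma(t)\|\}\leq C\|\cR(t)\|\qquad\text{for almost every }t\in I_\epsilon .
\end{equation}

\emph{A bounded function on the half-disc.}
For $z\in\HH$ with $|z-t_0|<\epsilon$, set
\[
\Psi(z)=\big(G(z,\xi)-\Gamma(z)+i(C_0+1)\Id\big)^{-1}.
\]
Since $\im G\geq0$, this function is holomorphic and $\|\Psi\|\leq1$. For real $t$, the matrix $(i\im G+i(C_0+1)\Id)^{-1}$ has purely imaginary entries and norm at most $1$. It differs from $\Psi$ by at most $\|\re G-\Gamma\|$. So \eqref{err} and \eqref{local} yield
\[
\int_{I_\epsilon}\|\re\Psi\|^2dt\leq C\epsilon^{R/4}.
\]
The same holds for $\Psi_b$.

\emph{Comparison.}
If $z$ is in the half-disc and $\im z\geq3\epsilon/8$, Lemma \ref{uh} gives
\[
\|\Psi-\Psi_b\|\leq\|G-G_b\|\leq C\epsilon^{-3}e^{-c\sqrt N}.
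\]
Apply Lemma \ref{disc} to the entries of $z\mapsto(\Psi-\Psi_b)(t_0+\epsilon z)$, with $\delta^2=C\epsilon^{R/4-1}$. By \eqref{R},
\[
\int_{|t-t_0|\leq\epsilon/2}\|\Psi-\Psi_b\|^2dt\leq CN^{-11Q-11}.
\]
Now use Chebyshev's inequality, here and in \eqref{half}. Outside a set of measure $CN^{-Q-1}$, we have
\[
\|\Psi-\Psi_b\|\leq N^{-5Q-5},\qquad\|G\|\leq N^{2Q+2},\qquad\|G_b\|\leq N^{2Q+2}.
\]
At such points, $G-G_b=\Psi^{-1}(\Psi_b-\Psi)\Psi_b^{-1}$ has norm at most $CN^{-Q-1}$. The theorem follows for large $N$. \qed

\section{Density of non-uniform hyperbolicity}\label{sec3}

Assumption (D) enters only through the next lemma.

\begin{lemma}\label{record}
Assume \textup{(D)}. There is $\nu>1$ such that, if the forward orbit of $x\in\supp\mu$ is dense in $\supp\mu$, then infinitely many $n$ satisfy
\begin{equation}\label{rec}
\dist(f^nx,f^mx)>n^{-\nu}\qquad\text{for all }0\leq m<n .
\end{equation}
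\end{lemma}

\begin{proof}
Choose $\nu>1$ with $1/(\nu-1)$ smaller than the upper box dimension of $\supp\mu$. Suppose that \eqref{rec} fails for all $n\geq n_0$, and let $N\geq n_0$. From $f^nx$ with $n\geq N$, we may pass to an earlier point of the orbit at distance at most $n^{-\nu}$. We repeat this until the index drops below $N$. The indices visited are distinct, so the total distance is at most $\sum_{j\geq N}j^{-\nu}\leq CN^{1-\nu}$.

Thus $\supp\mu$ is covered by $N$ closed balls of radius $CN^{1-\nu}$, for every $N\geq n_0$. Its upper box dimension is then at most $1/(\nu-1)$, a contradiction.
\end{proof}

We have no control over the later returns of the orbit to a bump placed at $f^nx$. The next two lemmas show that these returns cannot cancel the first visit. For $\beta\in\{0,1\}^d$, let $L_\beta$ be the Lagrangian $\{q=-(\diag\beta)p\}$.

\begin{lemma}\label{poly}
There is a polynomial $\cP$ in $2^d$ vector variables from $\wedge^d\C^{2d}$, indexed by $\beta$ and homogeneous in each of them, with the following properties. It does not vanish on the Pl\"ucker vectors of $(L_\beta)_\beta$. It vanishes on the Pl\"ucker vectors of any tuple of Lagrangians which all meet a common Lagrangian non-trivially.
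\end{lemma}

\begin{proof}
The complex Lagrangian Grassmannian is a projective variety, and non-trivial intersection is an algebraic condition. Since projections of projective varieties are closed, the tuples which meet a common Lagrangian form a Zariski closed set. It suffices to show that $(L_\beta)_\beta$ is not in this set.

We check by induction on $d$ that every isotropic subspace $L$ has trivial intersection with some $L_\beta$; this is a lemma of Arnold \cite{Ar}. Each $L_\beta$ is a sum of lines, one in each coordinate symplectic plane, with two choices in each plane. As $L$ is isotropic, one of the two lines in the first plane, say $\ell$, is not contained in $L$. The projection of $L\cap(\ell\oplus\C^{2d-2})$ to $\C^{2d-2}$ is isotropic. By induction, it has trivial intersection with some admissible sum $L'$ of lines in the other planes. Then $L\cap(\ell\oplus L')=0$.
\end{proof}

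\begin{lemma}\label{jensen}
There is $C_1$, depending only on $T$ and $I$, with the following property. Let $\chi:X\to[0,1]$ be continuous with $\chi(x)=1$, and let $0<s<1/C_1$. Suppose that the $2^d$ families $T^{s\chi\beta}$, $\beta\in\{0,1\}^d$, are $1$-reflectionless at $x$. Then, for $0<\eta<1$,
\[
\big|\{t\in I:\ \max_\beta\|Z^u_{s\chi\beta}(t,x)-Z^u(t,x)\|\leq\eta\}\big|\cdot\ln\frac1\eta\leq C_1\ln\frac1s .
\]
\end{lemma}

\begin{proof}
We abbreviate the subscript $s\chi\beta$ to $\beta$.

\emph{Far from the real axis, the first visit dominates.}
Let $z=iy$ with $y\geq1$. Since $h$ is negative definite on $S_\beta(z,x)$, this space is a graph $\{q=M_\beta p\}$, with $M_\beta$ symmetric and $\im M_\beta>0$. Let $\pi_{m,\beta}$ be the map $p_0\mapsto p_m$ along orbits $w_m=(p_m,q_m)$ starting in this space. We claim that
\begin{equation}\label{pi}
\sum_{m\geq1}\|\pi_{m,\beta}\|^2\to0\quad\text{as }y\to\infty,\text{ uniformly in }x,\chi,s,\beta .
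\end{equation}

In case (S), we have $M_\beta(x)=z-W(x)-\diag(s\chi(x)\beta)-M_\beta(fx)^{-1}$. Hence $\im M_\beta\geq y$ at every point. Since $p_1=M_\beta(fx)^{-1}p_0$, we get $\|\pi_{m,\beta}\|\leq y^{-m}$.

In case (R), write $w_{m+1}=e^{iyJ}w'$, where $w'$ is the image of $w_m$ under a bounded real symplectic matrix. From $h(w_{m+1})\leq0$ we get $e^y|w'_+|\leq e^{-y}|w'_-|$. Hence $|w_{m+1}|\leq Ce^{-y}|w_m|$ and $h(w_m)=h(w')\leq-c|w_m|^2$, with constants independent of $y$. As $|h(w_0)|\leq2|p_0||w_0|$, we also have $|w_0|\leq C|p_0|$. This proves \eqref{pi}.

Let $w_m$ be a stable orbit of $T$ and $w'_m$ a stable orbit of $T^{s\chi\beta}$. Then
\[
\omega(w_{m+1},w'_{m+1})-\omega(w_m,w'_m)=s\chi(f^mx)\,p_m^\top(\diag\beta)\,p'_m .
\]
Summing over $m\geq0$, we obtain
\begin{equation}\label{M}
\frac{M_\beta-M_0}s=-\diag\beta-\sum_{m\geq1}\chi(f^mx)\,\pi_{m,0}^\top(\diag\beta)\,\pi_{m,\beta}.
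\end{equation}
By \eqref{pi}, we can fix $z_*=iy_*$, depending only on $T$, such that the graphs of the matrices \eqref{M} at $z_*$ lie in a fixed compact neighborhood of $(L_\beta)_\beta$ on which $\cP\neq0$. These graphs are the spaces $\gamma S_\beta(z_*,x)$, where
\[
\gamma(p,q)=\big(s^{1/2}p,\ s^{-1/2}(q-M_0(z_*)p)\big).
\]
The map $\gamma$ is symplectic, and $\|\gamma^{\pm1}\|\leq Cs^{-1/2}$.

\emph{Jensen's inequality.}
For a symmetric matrix $Z$, let $\zeta(Z)$ be the Pl\"ucker vector of $\{w_+=Zw_-\}$, formed from the basis in which $w_-$ runs through the standard basis of $\C^d$. It is a polynomial in $Z$, and $|\zeta(Z)|\geq1$. Consider the holomorphic function on $\HH$
\[
D(z)=\cP\Big(\big((\wedge^d\gamma)\,\zeta(Z^s_\beta(z,x))\big)_\beta\Big).
\]
For small $s$, we have $|D|\leq s^{-C}$ on $\HH$. By homogeneity and the choice of $z_*$, we also have $|D(z_*)|\geq s^C$.

Let $I_\eta$ be the set in the statement. By \eqref{meet}, for almost every $t\in I_\eta$ we have $\det(Z^s_\beta-\overline{Z^u_\beta})=0$ for all $\beta$. The symmetric matrices
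\[
Z'_\beta=Z^s_\beta-\overline{Z^u_\beta}+\overline{Z^u_0}
\]
are within $\eta$ of the $Z^s_\beta$, and their graphs all meet the Lagrangian $\overline{U_0(t,x)}$. So $\cP$ vanishes at $((\wedge^d\gamma)\zeta(Z'_\beta))_\beta$, and it follows that $|D(t)|\leq s^{-C}\eta$.

The harmonic measure $\rho_*$ of $\HH$ at $z_*$ has density at least $c$ on $I$. Therefore
\[
-C\ln\frac1s\leq\ln|D(z_*)|\leq\int\ln|D(t)|\,d\rho_*(t)\leq C\ln\frac1s-c\,|I_\eta|\ln\frac1\eta .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We may assume that $\cN$ is open and consists of functions bounded by $1$. For $b\in\cN^d$, let $k(b)$ be the largest integer such that $T^b(t,\cdot)$ has at least $2k(b)$ zero exponents for almost every $t\in I$. Suppose that the theorem fails. Then $k(b)\geq1$ for all $b\in\cN^d$.

Let $b_0$ minimize $k(b)$, and put $k=k(b_0)$. Since $\sigma_{b_0}\sigma_b=\sigma_{b_0+b}$, we may replace $T$ by $T^{b_0}$ and shrink $\cN$. We are then in the following situation.
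\begin{enumerate}
\item For each $b\in\cN^d$, the family $T^b$ is $k$-reflectionless at $\mu$-almost every point, by Lemma \ref{kotani}.
\item There is a compact set $Y\subset I$ of positive measure such that $T(t,\cdot)$ has exactly $2k$ zero exponents for all $t\in Y$.
\end{enumerate}
Let $\kappa$ be given by tameness, $\nu$ by Lemma \ref{record}, and $C_1$ by Lemma \ref{jensen}. Fix
\begin{equation}\label{Q}
Q>2+8C_1\kappa\nu/|Y| .
\end{equation}
Let $\cG$ be the set given by Theorem \ref{reg}, and write $\cG_\xi=\{t:(t,\xi)\in\cG\}$. The set $X_0=\{\xi:|\cG_\xi|\geq|Y|/4\}$ has measure at least $1/4$.

Put $r_n=n^{-\nu}/2$ and $s_n=r_n^\kappa$. For each large $n$ and each $a$ in a countable dense subset of $X$, fix a function $\chi_{n,a}$ as in the definition of tameness, with center $a$ and radius $r_n$. The perturbations $s_n\chi_{n,a}\beta$ form a countable subset of $\cN^d$. We can therefore choose $x\in\supp\mu$ with three properties:
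\begin{itemize}
\item all these perturbations of $T$, including $T$ itself, are $k$-reflectionless at $x$;
\item the forward orbit of $x$ is dense in $\supp\mu$;
\item for every large $n$ there is $j\in[n/3,2n/3]$ with $f^jx\in X_0$.
\end{itemize}
The last property holds almost everywhere by Birkhoff's theorem.

Take a large $n$ satisfying \eqref{rec}. Choose $a$ with $\dist(a,f^nx)<r_n/2$, and let $\chi=\chi_{n,a}$. Then
\[
\chi(f^nx)=1,\qquad\chi(f^mx)=0\quad\text{for }0\leq m<n .
\]
Let $\xi=f^jx\in X_0$ with $j$ as above, and let $N=\lfloor n/3\rfloor-1$. Each perturbation $b=s_n\chi\beta$ vanishes at $f^m\xi$ for $|m|\leq N$, so Theorem \ref{reg} applies to it.

Cover $\cG_\xi$ by $O(N^{1/2})$ intervals of radius $N^{-1/2}/2$ centered in $\cG_\xi$. Outside a subset of $\cG_\xi$ of measure $O(N^{1/2-Q})$, we obtain $\|G(t,\xi)-G_b(t,\xi)\|\leq N^{-Q}$ for all $\beta$. The space $U$ is the range of $P^u=(\Id+JG)/2$, and $\|Z^u_b\|\leq1$. So for these $t$,
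\[
\|Z^u(t,\xi)-Z^u_b(t,\xi)\|\leq CN^{-Q}.
\]

The cocycles $T$ and $T^b$ agree at $f^jx,\dots,f^{n-1}x$. Thus the identity \eqref{wronsk}, which passes to boundary values, transports this estimate from $\xi$ to $f^nx$. The factors which appear are $\tau_{n-j}(t,f^nx)$ and its analogues for the $T^b$. By \eqref{half}, they have norm at most $N$ outside a subset of $I$ of measure $O(N^{-1/2})$. Hence, for large $n$,
\[
\max_\beta\|Z^u_{s_n\chi\beta}(t,f^nx)-Z^u(t,f^nx)\|\leq CN^{2-Q}
\]
on a subset of $I$ of measure at least $|Y|/8$.

Lemma \ref{jensen}, applied at $f^nx$, now gives
\[
\frac{|Y|}8\big((Q-2)\ln N-\ln C\big)\leq C_1\ln\frac1{s_n}=C_1\kappa(\nu\ln n+\ln2).
\]
Here $C$ does not depend on $n$. Letting $n\to\infty$ along the integers satisfying \eqref{rec}, we contradict \eqref{Q}. \qed

\subsection{Proof of Theorems \ref{general} and \ref{sch}}

Let $V$ be the space of real functions of the regularity considered in Theorem \ref{general}, and let $A$ have that regularity. The map $(t,b)\mapsto e^{tJ}A\sigma_b$ is continuous from $\R\times V^d$ to the space of cocycles. Apply Theorem \ref{main} to the family (R), with a small interval $I$ around $0$ and a small $\cN$. This gives non-uniformly hyperbolic cocycles arbitrarily close to $A$.

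For Theorem \ref{sch}, fix $E$ and $v$. Apply Theorem \ref{main} to the family (S) for $W+\diag v$, with a small interval $I$ around $E$ and a small $\cN$. We get $b$ and $t$ with $\lambda_d(t,v+b)>0$. Adding the constant $E-t$ to each component of $v+b$ gives a potential $v'$ close to $v$ with $\lambda_d(E,v')>0$. \qed

\begin{rem}\label{C0}
For $V=C(X,\R)$, assumption (D) can be replaced by the assumption that $\supp\mu$ is infinite. The amplitude $s$ can then be chosen independently of the radius of the bump. The proof applies with any large $n$, using a bump of small rational radius which avoids $x,\dots,f^{n-1}x$.
\end{rem}

\section{Genericity of density of non-uniform hyperbolicity}\label{sec4}

Let $L^j(z,v)$ be the sum of the $j$ largest exponents of the family (S) for $W+\diag v$. Given a bounded open interval $I$, let $\Omega\subset\HH$ be the half-disc with diameter $I$. Let $m_I$ be the harmonic measure of $\Omega$ at some point $z_I\in\Omega$. Its restriction to $I$ is equivalent to Lebesgue measure.

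\begin{lemma}\label{lsc}
The function $v\mapsto\int_I\lambda_d(E,v)\,dm_I(E)$ is lower semicontinuous on $C(X,\R^d)$.
\end{lemma}

\begin{proof}
For $z\in\HH$ we have $L^d(z,v)=-\int\ln|\det\tau_1(z,x)|\,d\mu(x)$. By Lemma \ref{uh}, this is harmonic in $z$ and continuous in $v$. It is bounded when $z$ and $v$ are bounded. The derivation of \eqref{lip} used no assumption on the exponents, and it shows that the boundary values of $L^d(\cdot,v)$ equal $L^d(E,v)$ for almost every $E\in I$. As in \cite{Av}, the Poisson formula gives
\[
\int_IL^d(E,v)\,dm_I(E)=L^d(z_I,v)-\int_{\partial\Omega\cap\HH}L^d(z,v)\,dm_I(z).
\]
The right side is continuous in $v$, by bounded convergence.

For each $E$, the function $L^{d-1}(E,\cdot)$ is an infimum of continuous functions, so it is upper semicontinuous. By Fatou's lemma, so is its integral over $I$. Since $\lambda_d=L^d-L^{d-1}$, the result follows.
\end{proof}

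\emph{Proof of Theorem \ref{generic}.}
Consider the set of $v\in V^d$ such that $\lambda_d(E,v)>0$ for a positive measure set of $E\in I$. It is open by Lemma \ref{lsc}, and dense by Theorem \ref{main}. Intersect these sets over all intervals $I$ with rational endpoints. \qed

\begin{thebibliography}{WXZ}

\bibitem[AM]{AM} M.~Aizenman and S.~Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. 157 (1993).

\bibitem[Ar]{Ar} V.~I.~Arnold, \emph{On a characteristic class entering into conditions of quantization}, Funct. Anal. Appl. 1 (1967).

\bibitem[Av]{Av} A.~Avila, \emph{Density of positive Lyapunov exponents for $\SL(2,\R)$-cocycles}, J. Amer. Math. Soc. 24 (2011), 999--1014.

\bibitem[BP]{BP} L.~Barreira and Ya.~Pesin, \emph{Nonuniform hyperbolicity}, Cambridge University Press, 2007.

\bibitem[BoV]{BoV} J.~Bochi and M.~Viana, \emph{The Lyapunov exponents of generic volume-preserving and symplectic maps}, Ann. of Math. 161 (2005).

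\bibitem[BV]{BV} C.~Bonatti and M.~Viana, \emph{Lyapunov exponents with multiplicity 1 for deterministic products of matrices}, Ergodic Theory Dynam. Systems 24 (2004), 1295--1330.

\bibitem[CF]{CF} S.~L.~Carvalho and D.~C.~P.~Freitas, \emph{The oracle theorem for matrix-valued Jacobi operators}, arXiv:2607.03507.

\bibitem[CS]{CS} W.~Craig and B.~Simon, \emph{Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices}, Comm. Math. Phys. 90 (1983).

\bibitem[DK]{DK} P.~Duarte and S.~Klein, \emph{Positive Lyapunov exponents for higher dimensional quasiperiodic cocycles}, Comm. Math. Phys. 332 (2014); arXiv:1211.4002.

\bibitem[Ga]{Ga} J.~B.~Garnett, \emph{Bounded analytic functions}, Academic Press, 1981.

\bibitem[GJY]{GJY} L.~Ge, S.~Jitomirskaya and J.~You, \emph{Kotani theory, Puig's argument, and stability of the Ten Martini Problem}, arXiv:2308.09321.

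\bibitem[GM]{GM} I.~Ya.~Gol'dsheid and G.~A.~Margulis, \emph{Lyapunov indices of a product of random matrices}, Russian Math. Surveys 44 (1989).

\bibitem[KS]{KS} S.~Kotani and B.~Simon, \emph{Stochastic Schr\"odinger operators and Jacobi matrices on the strip}, Comm. Math. Phys. 119 (1988).

\bibitem[Re]{Re} C.~Remling, \emph{The absolutely continuous spectrum of Jacobi matrices}, Ann. of Math. 174 (2011).

\bibitem[WXZ]{WXZ} D.~Wang, D.~Xu and Q.~Zhou, \emph{Hyperbolicity for one-frequency analytic quasi-periodic (Hermitian)-symplectic cocycles}, arXiv:2503.15281.

\bibitem[Xu]{Xu} D.~Xu, \emph{Density of positive Lyapunov exponents for symplectic cocycles}, J. Eur. Math. Soc. 21 (2019); arXiv:1506.05403.

\end{thebibliography}

\end{document}
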